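# Difference sets of colour classes: a counterexample to Green's partition problem, and the universality of Katznelson's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We partition $\mathbb F_2^n$ into eight sets $A_i$ such that no sumset $A_i+A_i$ contains a coset of codimension at most $\frac16\log_2 n$. This answers Problem 53 of Green's list in the negative. The same construction works in $\mathbb Z$, so the one-cell form of Katznelson's question admits no bounds in terms of the number of colours.

We then show that the union form behaves in the opposite way. If it holds in one infinite abelian group, then it holds in every abelian group, with uniform bounds. It is also equivalent to its special case for real-analytic skew products $(x,y)\mapsto(x+\alpha,y+h(x))$ on $\mathbb T\times\mathbb T^2$. We do not settle Katznelson's question itself.

## 1. Introduction

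Write $\mathbb T=\mathbb R/\mathbb Z$, and let $\|\cdot\|$ be the sup-distance to $0$ in $\mathbb T^d$. Katznelson's question [Ka] can be put in two ways. Given a finite partition $\mathbb Z=A_1\cup\dots\cup A_r$:

* **Union form.** Does $\bigcup_i(A_i-A_i)$ contain a Bohr neighbourhood of $0$?
* **One-cell form.** Does some $A_i-A_i$ contain a Bohr neighbourhood of $0$?

As qualitative statements the two are equivalent [GKR, §4.1]. It is open even whether some $A_i-A_i$ must contain a *translate* of a Bohr neighbourhood [GKR, Question 5]. Green posed the quantitative finite-field version of this weakest form.

> **Green's problem** [Gr, Problem 53]. Suppose $\mathbb F_2^n$ is partitioned into sets $A_1,\dots,A_K$. Does $A_i+A_i$ contain a coset of codimension $O_K(1)$ for some $i$?

### Previous results

Density alone does not suffice for such conclusions, by the constructions of Kříž [Kr] and Ruzsa [Ru]. A Hamming ball of constant density in $\mathbb F_2^n$ can have a sumset with no coset of codimension $o(\sqrt n)$. In the other direction, Sanders [Sa] showed that the sumset of a set of constant density contains a coset of dimension $\Omega(n)$. Jaber and Kumar [JK] recently answered Green's problem positively for certain partitions into three sets involving Hamming balls. To my knowledge, no counterexample was known for any $K$.

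Katznelson's question has a positive answer for nilsystems, by Host, Kra and Maass [HKM]. Glasscock, Koutsogiannis and Richter [GKR] proved it for certain towers of circle extensions of rotations. As next steps they proposed extensions by $\mathbb T^2$ [GKR, §5.1] and the groups $\mathbb Z^k$ [GKR, Question 8]. Griesmer [Gri] showed that a positive answer for the infinite-rank group $\bigoplus_{\mathbb N}\mathbb Z$ would give one for every countable abelian group.

### New results

**Theorem A.** Green's problem has a negative answer. More precisely:

1. For all large $n$, there is a partition of $\mathbb F_2^n$ into eight sets $A_i$ such that no $A_i+A_i$ contains a coset of codimension at most $\frac16\log_2 n$.
2. For every $d$, there is a partition of $\mathbb Z$ into eight periodic sets $A_i$ such that no $A_i-A_i$ contains a set $\{k:\|(k-k_0)\alpha\|<1/d\}$ with $k_0\in\mathbb Z$ and $\alpha\in\mathbb T^d$.

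For the second result, let $G$ be a discrete abelian group and $S\subseteq G$.

* A colouring $c$ of $G$ is *proper for $S$* if $c(x+s)\ne c(x)$ for all $x\in G$ and $s\in S$. Let $\chi(G,S)$ be the least number of colours needed, or $\infty$ if no finite number suffices.
* $S$ is *$d$-recurrent* if for every homomorphism $\phi:G\to\mathbb T^d$ there is $s\in S$ with $\|\phi(s)\|<1/d$. It is *Bohr recurrent* if it is $d$-recurrent for all $d$.
* $\mathrm{Kat}(G)$ is the assertion that $\chi(G,S)=\infty$ for every Bohr recurrent $S\subseteq G$. This is the union form of Katznelson's question in $G$.

Following [GKR], a system $(X,T)$ has *Bohr$_0$ large returns* if, for each $\varepsilon>0$, the set $\{k\in\mathbb N:\inf_x \mathrm{dist}(x,T^kx)<\varepsilon\}$ contains the positive elements of a Bohr neighbourhood of $0$.

**Theorem B.** Fix an irrational $\alpha\in\mathbb T$. The following are equivalent.

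1. $\mathrm{Kat}(\mathbb Z)$ holds.
2. $\mathrm{Kat}(G)$ holds for at least one infinite abelian group $G$.
3. $\mathrm{Kat}(G)$ holds for every abelian group $G$.
4. For every $r$ there is $d$ such that $\chi(G,S)>r$ for every abelian group $G$ and every $d$-recurrent $S\subseteq G$.
5. For every $r$ there is $D(r)$ such that, for every $n$ and every partition of $\mathbb F_2^n$ into $r$ sets, $\bigcup_i(A_i+A_i)$ contains a subspace of codimension at most $D(r)$.
6. For every continuous $h:\mathbb T\to\mathbb R^2$, the map $(x,y)\mapsto(x+\alpha,y+h(x))$ of $\mathbb T\times\mathbb T^2$ has Bohr$_0$ large returns.

If $\liminf_{q\to\infty}q^{-1}\log\|q\alpha\|=-\infty$, then (6) may be restricted to real-analytic $h$.

So the finite-field model of Katznelson's question is equivalent to the original, and so is Question 8 of [GKR]. Statement (6) with fibre $\mathbb T$ in place of $\mathbb T^2$ is a theorem of [GKR]. Adding one dimension to the fibre already gives the whole problem.

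Colourings by cosets show that $D(r)\ge\lfloor\log_2r\rfloor$. Quadratic colourings force exponentially more.

**Theorem C.** For all large $k$ and $r=2^k$, some $\mathbb F_2^n$ has a partition into $r$ sets such that $\bigcup_i(A_i+A_i)$ contains no subspace of codimension at most $r^{1/4}$.

Cells of a partition are allowed to be empty throughout.

## 2. Preliminaries

We use three elementary facts.

* A homomorphic image of a $d$-recurrent set is $d$-recurrent.
* Every $d$-recurrent set has a finite $d$-recurrent subset, because $\mathrm{Hom}(G,\mathbb T^d)$ is compact.
* If $S\subseteq H\le G$, then $S$ is $d$-recurrent in $H$ if and only if it is so in $G$, because characters extend. Also $\chi(G,S)=\chi(H,S)$, by colouring each coset separately.

Write $\mathcal D(E)=E-E+E-E$. We need the following form of the Bogolyubov–Følner theorem [Fø].

**Lemma 2.1.** Suppose a finitely generated abelian group $G$ is covered by $K$ sets. Then for one of them, $E$, there is a set $\Gamma$ of at most $2K^2$ nontrivial characters $G\to S^1$ such that:

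(i) $\mathcal D(E)\supseteq\{x:\operatorname{Re}\gamma(x)\ge0\text{ for all }\gamma\in\Gamma\}$;

(ii) if $H$ is a finite subgroup on which every $\gamma\in\Gamma$ is nontrivial, then $\mathcal D(E)$ meets every coset of $H$.

*Proof.* Take an invariant mean $\mu$ on $G$ and a set $E$ of the cover with $\delta=\mu(E)\ge1/K$. The function $\varphi(x)=\mu(E\cap(E+x))$ is real and positive definite. Hence $\varphi(x)=\int\gamma(x)\,d\sigma(\gamma)$ for a positive measure $\sigma$ of mass $\delta$.

Let $\mathbb E$ denote averages along a Følner sequence. Dominated convergence and Cauchy–Schwarz give
$$\sigma(\{1\})=\lim\mathbb E_{x,y}\,\varphi(x-y)=\lim\mu\big((\mathbb E_x1_{E+x})^2\big)\ge\delta^2,$$
and
$$\psi(x):=\lim\mathbb E_y\,\varphi(x+y)\varphi(y)=\sum_\gamma\sigma(\{\gamma\})^2\gamma(x).$$
The function $\psi$ is real and vanishes outside $\mathcal D(E)$.

Let $\Gamma$ consist of the nontrivial $\gamma$ with $\sigma(\{\gamma\})\ge\delta^3/2$, so that $|\Gamma|\le2\delta^{-2}$. The trivial character contributes at least $\delta^4$ to $\psi$. The nontrivial characters outside $\Gamma$ contribute at most $\delta^4/2$ in absolute value. Thus $\psi>0$ on the set in (i). In (ii), averaging over a coset of $H$ kills the terms from $\Gamma$, so the average of $\psi$ is positive. ∎

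## 3. Proof of Theorem A

Six sets of Kříž–Ruzsa type will cover all of the group except a polynomially sparse set $B$. Their difference sets miss a Hamming ball. We then show that a random Cayley graph induces on $B$ a graph with no long paths. The Cayley graph has no short odd cycles, so $B$ splits into two independent sets. Breaking a leftover set into small pieces is reminiscent of Beck's argument for the local lemma [Be].

### 3.1 The groups

Let $M$ be large. All asymptotic notation refers to $M\to\infty$. Put
$$\ell=\log_2M,\qquad b=\lceil\ell^2\rceil,\qquad \rho=\lfloor\ell\rfloor,\qquad m=\lceil M^{6/5}\rceil,\qquad L=\lfloor0.8\,Mb/\ell\rfloor .$$
We work in
$$G=\prod_{j=1}^M(C_j\times Z_j),$$
and call the factor $C_j\times Z_j$ the $j$-th *block*. There are two cases.

* **Binary case.** $C_j=\mathbb Z/2$, $Z_j=\mathbb F_2^b$, and $\omega_j=-1$. Put $\Lambda=\mathbb F_2^m$.
* **Cyclic case.** $C_j=\mathbb Z/q_j$ and $Z_j=\mathbb Z/p_j$, for distinct primes $q_j\in[M^2,2M^2]$ and $p_j\in[2^b,2^{b+1}]$. Put $\omega_j=e^{\pi i(q_j-1)/q_j}$ and $\Lambda=\mathbb Z^m$. Here $G$ is cyclic.

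In both cases $\omega_j^t$ is well defined for $t\in C_j$, and
$$|\omega_j+1|\le1/M,\qquad|Z_j|\ge2^b,\qquad|G|=2^{(1+o(1))Mb}.$$
Let $g\in G$ have every block equal to $(1,0)$. Let $U\subseteq G$ be the set of elements with at most $\rho$ nonzero blocks.

**Proposition 3.1.** Let $s_1,\dots,s_m$ be independent uniform elements of $G$, and let $S=\{s_1,\dots,s_m\}$. With probability $1-o(1)$, there is a partition $G=A_0\cup\dots\cup A_7$ such that
$$(A_i-A_i)\cap(g+U)=\emptyset\quad(0\le i\le5),\qquad(A_i-A_i)\cap S=\emptyset\quad(i=6,7).$$

*Proof.* Let $\mathcal G$ be the graph on $G$ joining each $x$ to each $x\pm s_i$. Let $\Phi:\Lambda\to G$ be the homomorphism with $\Phi(e_i)=s_i$, and let $\Phi_j:\Lambda\to Z_j$ be its $Z_j$-component.

**Step 1: the generators are in general position.** A *walk* is a sequence $w_1=0,w_2,\dots,w_L$ in $\Lambda$ whose steps have the form $\pm e_i$. The number of walks is at most
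$$(2m)^L=2^{(0.96+o(1))Mb}.\tag{1}$$
Call block $j$ *good* for a walk if $\Phi_j$ is injective on the set $\{w_1,\dots,w_L\}$.

If $w$ is a nonzero difference of two elements of a walk, then $\Phi_j(w)$ is uniform in $Z_j$. In the cyclic case this holds because the entries of $w$ have absolute value less than $L<p_j$. So each block fails to be good with probability at most $L^22^{-b}$, independently over $j$.

Since $\log_2L=o(b)$, the probability that a given walk has fewer than $M/50$ good blocks is at most
$$2^M(L^22^{-b})^{49M/50}=2^{-(0.98-o(1))Mb}.$$
By (1), with probability $1-o(1)$,
$$\text{every walk has at least }M/50\text{ good blocks.}\tag{2}$$
Fix $s_1,\dots,s_m$ satisfying (2).

It follows that $\mathcal G$ has no loop and no odd cycle of length less than $L$. Indeed, a closed path of odd length $k<L$ lifts to $w_1,\dots,w_{k+1}$, which we extend to a walk. The coordinate sum of $w_{k+1}$ is odd, so $w_{k+1}\ne w_1$. But $\Phi(w_{k+1})=\Phi(w_1)$, so no block is good, contrary to (2).

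**Step 2: the first six sets.** For $1\le i\le5$, $1\le j\le M$ and $z\in Z_j$, choose independent uniform points $\xi_{i,j,z}$ on the complex unit circle. For $x=(t_j,z_j)_{j\le M}\in G$, define
$$f_i(x)=\sum_{j=1}^M\operatorname{Re}\big(\omega_j^{t_j}\xi_{i,j,z_j}\big)\quad(1\le i\le5),\qquad f_0=-(f_1+\dots+f_5).$$

Let $u\in U$ and $1\le i\le 5$, and consider $f_i(x+g+u)+f_i(x)$. A block where $u$ vanishes contributes at most $1/M$ in absolute value. Any other block contributes at most $2$. With $W=5(2\rho+1)$, we therefore have
$$|f_i(x+g+u)+f_i(x)|\le W\qquad(0\le i\le5).$$
So the sets $A_i=\{x:f_i(x)>W\}$, $0\le i\le5$, satisfy $(A_i-A_i)\cap(g+U)=\emptyset$, whatever the choice of $\xi$.

Let $B=G\setminus(A_0\cup\dots\cup A_5)$. On $B$, the six functions $f_i$ are at most $W$ and sum to zero. Hence
$$|f_i(x)|\le5W\qquad(x\in B,\ 1\le i\le5).\tag{3}$$

**Step 3: $B$ contains no long path.** Fix $x\in G$ and a walk with $L$ distinct elements. Put $x_k=x+\Phi(w_k)$. Let $J$ be the set of good blocks, and condition on all $\xi_{i,j,z}$ with $j\notin J$.

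For $j\in J$, the points $x_1,\dots,x_L$ have distinct $Z_j$-coordinates. So the $5L$ variables $f_i(x_k)$, with $1\le i\le5$ and $1\le k\le L$, depend on disjoint sets of the remaining $\xi$'s. They are therefore conditionally independent.

Each of them is a constant plus a sum of $|J|\ge M/50$ independent copies of the cosine of a uniform angle. By the Berry–Esseen theorem, each lies in $[-5W,5W]$ with probability $O(W/\sqrt M)=M^{-1/2+o(1)}$. By (3),
$$\Pr(x_1,\dots,x_L\in B)\le M^{-(5/2-o(1))L}=2^{-(2-o(1))Mb}.$$

Every path in $\mathcal G$ with $L$ distinct vertices arises from some $x$ and some such walk. By (1), the probability that $B$ contains one is at most
$$2^{(1+0.96-2+o(1))Mb}=o(1).$$
Fix $\xi$ so that $B$ contains no such path.

**Step 4: the last two sets.** The subgraph of $\mathcal G$ induced on $B$ has no cycle of length at least $L$, by Step 3. It has no shorter odd cycle and no loop, by Step 1. So it is bipartite, and we let $A_6,A_7$ be its two sides. Finally, shrink $A_0,\dots,A_5$ to disjoint sets with the same union. ∎

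### 3.2 Proof of Theorem A(1)

Take the binary case, with $M$ the largest integer such that $M(b+1)\le n$. Then $M=n^{1-o(1)}$. Put $d=\lfloor\frac16\log_2n\rfloor$, so that $d\le\rho$ for large $n$.

The set $g+U$ meets every coset of codimension at most $d$ in $G$. Indeed, a quotient of $G$ of dimension at most $d$ is spanned by the images of at most $d$ standard basis vectors, so $U$ maps onto it.

There are at most $2^{(n+1)d}$ such cosets. The random set $S$ misses a given one with probability at most
$$\exp(-m2^{-d})\le\exp\big(-n^{31/30-o(1)}\big).$$
So with probability $1-o(1)$, the set $S$ meets all of them.

Proposition 3.1 now gives a partition of $G$ in which no $A_i+A_i$ contains a coset of codimension at most $d$. Pull it back under a linear surjection $\mathbb F_2^n\to G$. The image of a coset of codimension at most $d$ is again such a coset, so the pulled-back partition has the required property. ∎

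### 3.3 Proof of Theorem A(2)

Fix $d$ and put $K=(2d)^d$. Take the cyclic case, with $M$ large in terms of $d$. In particular, assume $\rho\ge2K^2$.

Consider the sets
$$x_0+\{x:\operatorname{Re}\gamma(x)\ge0\text{ for all }\gamma\in\Gamma\},\qquad x_0\in G,\quad\Gamma\subseteq\widehat G,\quad|\Gamma|\le2K^2.\tag{4}$$
There are at most $|G|^{2K^2+1}$ of them. Each has density at least $4^{-2K^2}$, by the pigeonhole principle applied to quarter circles. Since $m/\log|G|\to\infty$, the set $S$ meets all of them with probability $1-o(1)$.

Fix such an $S$ for which the conclusion of Proposition 3.1 also holds. Pull the partition back under a surjective homomorphism $\pi:\mathbb Z\to G$.

Let $N=\{k:\|(k-k_0)\alpha\|<1/d\}$. Cut $\mathbb T^d$ into $K$ half-open cubes $Q$ of side $1/(2d)$. The sets $\pi(\{k:k\alpha\in Q\})$ cover $G$. Let $E$ and $\Gamma$ be given by Lemma 2.1 for this cover. Then
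$$\pi(N)\supseteq\pi(k_0)+\mathcal D(E).$$

By Lemma 2.1(i), $\pi(N)$ contains a set of the form (4), so it meets $S$.

For each $\gamma\in\Gamma$, choose a block on which $\gamma$ is nontrivial. The sum $H$ of these blocks lies in $U$. By Lemma 2.1(ii), $\pi(N)$ meets $g+H$, and hence it meets $g+U$.

Each $A_i-A_i$ misses $S$ or misses $g+U$. So none of them contains $\pi(N)$, and no pulled-back difference set contains $N$. ∎

## 4. Proof of Theorem B

The implications (4)⇒(3)⇒(1)⇒(2) are immediate.

For (4)⇒(5), the complement $S$ of $\bigcup_i(A_i+A_i)$ satisfies $\chi(\mathbb F_2^n,S)\le r$, so it is not $d$-recurrent. The kernel of a homomorphism witnessing this has codimension at most $d$ and misses $S$.

For (1)⇒(6), partition the space into finitely many sets of diameter less than $\varepsilon$. Colour $k\in\mathbb Z$ by the set containing $T^kx$, for a fixed point $x$. This colouring is proper for the set of positive integers that are not $\varepsilon$-return times. By (1), that set is not Bohr recurrent.

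For the rest of the section, **assume that (4) fails for some $r$**. Necessarily $r\ge2$. We show that (2), (5) and (6) fail. Put $r_1=r^9$.

### 4.1 Changing the group

The first part of the next proof is a two-copy variant of Griesmer's lift to four-term sums [Gri, §3]. The new point is that the colouring survives reduction of the coordinates modulo unrelated integers.

**Lemma 4.1.** For every $d$ there are $n$ and a finite $d$-recurrent set $R\subseteq\mathbb Z^n$ with the following property. Suppose the integers $m_1,\dots,m_n$ are all at least $3$, or are all equal to $2$. Then the image of $R$ in $\prod_i\mathbb Z/m_i$ has a proper colouring with $r_1$ colours.

*Proof.* Let $K=(2d)^{2d}$. Since (4) fails, there is a finite $2K^2$-recurrent set $S$ in an abelian group $G$, with a proper $r$-colouring $c$. We may assume that $S$ generates $G$.

In the free abelian group with basis $\{e_a,e'_a:a\in G\}$, consider
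$$R_0=\{e_a-e_b+e'_{a'}-e'_{b'}:\ a-b+a'-b'\in S\}.$$

We claim that $R_0$ is $d$-recurrent. Let $\phi$ be a homomorphism to $\mathbb T^d$. Cut $\mathbb T^{2d}$ into $K$ half-open cubes of side $1/(2d)$, and partition $G$ according to the cube containing $(\phi(e_a),\phi(e'_a))$. By Lemma 2.1(i), $\mathcal D(E)$ meets $S$ for some cell $E$. This gives $v\in R_0$ with $a,b,a',b'\in E$, and then $\|\phi(v)\|<1/d$.

Choose a finite $d$-recurrent set $R\subseteq R_0$. It lies in $\mathbb Z^V\times\mathbb Z^V=\mathbb Z^n$ for some finite $V\subseteq G$. Write elements of the quotient $\prod_i\mathbb Z/m_i$ as pairs $(x,x')$. We define colourings of the quotient, and check the effect of adding $e_a-e_b+e'_{a'}-e'_{b'}$, where $s=a-b+a'-b'\in S$.

*All moduli at least $3$.* For a residue $z$ modulo $m_i$ and $t\in\{0,1,2\}$, let $[z]_t$ be its representative in $\{t,\dots,t+m_i-1\}$. Put
$$\sigma_t(x)=\sum_{y\in V}[x_y]_t\,y\in G,$$
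and define $\sigma_t(x')$ in the same way. Colour $(x,x')$ by the nine values
$$c\big(\sigma_t(x)+\sigma_{t'}(x')\big),\qquad t,t'\in\{0,1,2\}.$$

For a given residue and sign, the identity $[z\pm1]_t=[z]_t\pm1$ fails for at most one $t$. At most two coordinates of $x$ change, so for some $t$ the sum $\sigma_t(x)$ increases by exactly $a-b$. Likewise, for some $t'$ the sum $\sigma_{t'}(x')$ increases by $a'-b'$. For this pair the argument of $c$ increases by $s$, so the colour changes.

*All moduli equal to $2$.* Put $\sigma(x)=\sum_{y:\,x_y=1}y\in G$, and let $|x|$ be the Hamming weight. Colour $(x,x')$ by
$$|x|\bmod3,\qquad|x'|\bmod3,\qquad c\big(\sigma(x)+\sigma(x')\big),\qquad c\big(\sigma(x)-\sigma(x')\big).$$
This uses $9r^2\le r_1$ colours.

Each weight changes by $0$ or $\pm2$. If the first two entries are unchanged, then both weights are unchanged. In that case $\sigma(x)$ changes by $\pm(a-b)$ and $\sigma(x')$ changes by $\pm(a'-b')$. One of $\sigma(x)\pm\sigma(x')$ then changes by $\pm s$, so the colour changes. ∎

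Take all moduli equal to $2$ and $d\ge2$. The image of $R$ then meets every subspace of codimension at most $d$, and it has a proper $r_1$-colouring. So (5) fails.

Next take all moduli equal to a prime $p$. We obtain $d$-recurrent sets $S_d\subseteq\mathbb F_p^{n_d}$ with proper colourings $c_d:\mathbb F_p^{n_d}\to\mathbb Z/r_1$. Normalize so that $c_d(0)=0$. On $\bigoplus_d\mathbb F_p^{n_d}$, the colouring $\sum_dc_d(x_d)$ is proper for the Bohr recurrent set $\bigcup_dS_d$. Therefore
$$\mathrm{Kat}\Big(\bigoplus\nolimits_{\mathbb N}\mathbb F_p\Big)\text{ fails for every prime }p.\tag{5}$$

### 4.2 From colourings to plane curves

The next lemma is where two fibre dimensions are needed. In the plane, one can pass continuously from one proper colouring to another without any difference vanishing. On the line, the intermediate value theorem can prevent this, which is the basis of the proof in [GKR].

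**Lemma 4.2.** Let $\delta=1/(12r_1)$. For every $d$ there are a finite $d$-recurrent set $R\subseteq\mathbb Z^n$, a vector $\theta\in\mathbb R^n$, and a trigonometric polynomial $F:\mathbb T\to\mathbb C$ such that
$$2\delta<|F(x+v\cdot\theta)-F(x)|<\tfrac14\qquad(x\in\mathbb T,\ v\in R).$$

*Proof.* Apply Lemma 4.1 with distinct odd primes as moduli, and let $P$ be their product. We get a homomorphism $\pi:\mathbb Z^n\to\mathbb Z/P$ and a colouring $\kappa:\mathbb Z/P\to\{1,\dots,r_1\}$ that is proper for $\pi(R)$. Choose $\theta_i\equiv\pi(e_i)/P\pmod1$.

For $j\in\mathbb Z/P$, define
$$F_0\Big(\frac{j+u}P\Big)=\begin{cases}\kappa(j)\cos\pi u+i\,\kappa(j+1)\sin\pi u,&0\le u\le\frac12,\\[2pt] \kappa(j+1)\,e^{\pi i(1-u)},&\frac12\le u\le1.\end{cases}$$
This is a continuous function on $\mathbb T$.

For $v\in R$, the quantity $|F_0(x+v\cdot\theta)-F_0(x)|$ equals either $(a^2\cos^2\pi u+b^2\sin^2\pi u)^{1/2}$ or $|b|$. Here $a$ and $b$ are differences of distinct colours. So the quantity lies in $[1,r_1-1]$. Take $F$ to be a trigonometric polynomial within $\delta/4$ of $F_0/(4r_1)$. ∎

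### 4.3 Combining the scales

We use a lacunary sum of coboundaries, in the style of Furstenberg [Fu].

**Lemma 4.3.** Let $Y$ be a countably infinite subgroup of $\mathbb T$. There is a set $S\subseteq Y$, Bohr recurrent in the discrete group $Y$, and a function $H:\mathbb T\times Y\to\mathbb C$, continuous in its first variable, such that
$$H(x,t+t')=H(x,t)+H(x+t,t')\qquad(x\in\mathbb T,\ t,t'\in Y)$$
and
$$\delta<|H(x,s)|<\tfrac13\qquad(x\in\mathbb T,\ s\in S).$$

*Proof.* Enumerate $Y=\{t_1,t_2,\dots\}$. Let $R_d\subseteq\mathbb Z^{n_d}$, $\theta_d$ and $F_d$ be given by Lemma 4.2. We choose positive integers $q_d$ and finite $d$-recurrent sets $S_d\subseteq Y$ by induction. Write
$$\Delta_d(x,t)=F_d(q_d(x+t))-F_d(q_dx),\qquad N_d(t)=\max_x|\Delta_d(x,t)|.$$
We require:

* (a) $2\delta<|\Delta_d(x,s)|<\frac14$ for $x\in\mathbb T$ and $s\in S_d$;
* (b) $\sum_{j<d}N_j(s)<\delta/2$ for $s\in S_d$;
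* (c) $N_d(t)<2^{-d}\delta$ for $t\in S_1\cup\dots\cup S_{d-1}\cup\{t_1,\dots,t_d\}$.

We have $N_d(t)\le\|F_d'\|_\infty\|q_dt\|$. By simultaneous Dirichlet approximation, (c) holds for arbitrarily large $q_d$.

Let $\eta\in\mathbb T^{n_d}$ be the image of $\theta_d/q_d$. The points $s=v\cdot\eta$, for $v\in R_d$, satisfy (a). They tend to $0$ as $q_d\to\infty$, so they also satisfy (b) once $q_d$ is large. Fix such a $q_d$ satisfying (c).

Conditions (a) and (b) are open in $\eta$, and $Y$ is dense in $\mathbb T$. So we may perturb $\eta$ into $Y^{n_d}$. Put $S_d=\{v\cdot\eta:v\in R_d\}$. This is a homomorphic image of $R_d$, so it is $d$-recurrent in $Y$. This completes the induction.

Let $S=\bigcup_dS_d$ and $H=\sum_d\Delta_d$. By (c), the series converges uniformly in $x$ for each $t\in Y$. The cocycle identity holds term by term.

For $s\in S_d$, conditions (b) and (c) give $\sum_{j\ne d}N_j(s)<\delta$. Together with (a), this gives $\delta<|H(x,s)|<\frac14+\delta\le\frac13$. ∎

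**Failure of (2).** Identify $\mathbb C$ with $\mathbb R^2$, and partition $\mathbb T^2$ into finitely many sets of Euclidean diameter at most $\delta$. Colour $t\in Y$ by the set containing $H(0,t)\bmod\mathbb Z^2$.

For $s\in S$, the difference $H(0,t+s)-H(0,t)=H(t,s)$ is at distance more than $\delta$ from $\mathbb Z^2$. So the colouring is proper, and $\mathrm{Kat}(Y)$ fails.

Every infinite abelian group contains one of the following: $\mathbb Z$, a Prüfer group $\mathbb Z(p^\infty)$, a sum $\bigoplus\mathbb Z/p$ over infinitely many distinct primes, or $\bigoplus_{\mathbb N}\mathbb F_p$. The first three embed in $\mathbb T$, and the last is covered by equation (5). Failure of $\mathrm{Kat}$ passes from a subgroup to the whole group. Hence (2) fails.

**Failure of (6).** Take $Y=\mathbb Z\alpha$ and $h(x)=H(x,\alpha)$. The skew product satisfies
$$T^k(x,y)=\big(x+k\alpha,\ y+H(x,k\alpha)\big)\qquad(k\in\mathbb Z).$$
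If $k\alpha\in S$, then $T^k$ moves every point by more than $\delta$, and so does $T^{-k}$. The set $\{|k|:k\alpha\in S\}\subseteq\mathbb N$ is Bohr recurrent. So $T$ does not have Bohr$_0$ large returns.

**Analyticity.** Suppose $\liminf q^{-1}\log\|q\alpha\|=-\infty$. Choose each $q_d$ far along a sequence realizing this limit. Condition (c) can still be met, because every element of $Y$ is an integer multiple of $\alpha$.

Since $F_d$ is a trigonometric polynomial, there is a constant $C_d$, independent of $q_d$, with
$$\sup_{|\operatorname{Im}z|\le d}|\Delta_d(z,\alpha)|\le C_de^{C_dq_d}\|q_d\alpha\|.$$
We can make the right side less than $2^{-d}$. Then $h$ is the restriction of an entire function, so it is real-analytic. This completes the proof of Theorem B. ∎

## 5. Proof of Theorem C

Let $t=\lfloor k/6\rfloor$. For each $I\subseteq\{1,\dots,k\}$ of size $2t+1$, fix a bijection $i:\mathbb Z/(2t+1)\to I$. On $G_I=\mathbb F_2^{\mathbb Z/(2t+1)}$, define
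$$Q_I(x)=\sum_vx_vx_{v+1}\,e_{i(v)}\in\mathbb F_2^k.$$
Colour $G=\bigoplus_IG_I$ by $Q=\sum_IQ_I$. This uses $r=2^k$ colours.

Suppose that the union of the sumsets of the colour classes contains $H=\bigcap_{j=1}^d\ker\phi_j$, where the $\phi_j$ are linear forms. This means that for each $h\in H$ there is $x$ with $Q(x+h)=Q(x)$.

For $\lambda\in\mathbb F_2^k$, let $R_\lambda$ be the radical of the bilinear form associated with the quadratic form $\lambda\cdot Q$. For $h\in R_\lambda$ and all $x$,
$$\lambda\cdot Q(x+h)=\lambda\cdot Q(x)+\lambda\cdot Q(h).$$
So $\lambda\cdot Q$ is linear on $R_\lambda$, and it vanishes on $R_\lambda\cap H$. Hence there are $a_j(\lambda)\in\mathbb F_2$ with
$$\lambda\cdot Q(h)=\sum_{j=1}^da_j(\lambda)\phi_j(h)\qquad(h\in R_\lambda).\tag{6}$$

Fix $I$ and abbreviate $\mu_v=\lambda_{i(v)}$. Define $h\in G_I$ by
$$h_v=\mu_{v+1}\mu_{v+3}\cdots\mu_{v+2t-1}.$$
Both $\mu_{v-1}h_{v-1}$ and $\mu_vh_{v+1}$ equal $\mu_v\mu_{v+2}\cdots\mu_{v+2t}$. Their equality for all $v$ says exactly that $h\in R_\lambda$. Moreover,
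$$\lambda\cdot Q(h)=\sum_v\mu_vh_vh_{v+1}=(2t+1)\prod_{i\in I}\lambda_i=\prod_{i\in I}\lambda_i.$$

By equation (6), every squarefree monomial of degree $2t+1$ in $\lambda$ lies in the span of the functions $a_j(\lambda)\prod_{i\in J}\lambda_i$, where $j\le d$ and $|J|=t$. Squarefree monomials are linearly independent as functions on $\mathbb F_2^k$. Therefore
$$d\ \ge\ \binom k{2t+1}\Big/\binom kt=2^{(\mathrm H(1/3)-\mathrm H(1/6)+o(1))k},$$
where $\mathrm H$ is binary entropy. Since $\mathrm H(1/3)-\mathrm H(1/6)>0.26$, we get $d>r^{1/4}$ for large $k$. ∎

## 6. What remains open

Theorem A does not refute Katznelson's question, because its cells avoid two different sets, $g+U$ and $S$. By Theorem B, this is the only gap. Katznelson's question has a negative answer if and only if, with a fixed number of colours and for every $d$, all cells can be made to avoid one common $d$-recurrent set of differences, in any abelian group.

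Green's problem remains open for $3\le K\le7$. I also do not know whether the order $\log n$ in Theorem A(1) can be improved when the number of cells is fixed.
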